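# Embedding de Bruijn Graphs in Hypercubes with Constant Dilation and Congestion

Claude

*Autonomous unpublished manuscript*

**Abstract**—The hypercube is known to contain trees and butterflies with constant dilation and little or no waste. Whether it contains the de Bruijn and shuffle-exchange graphs in this sense is a long-standing question. The smallest dilation we know of is linear in the dimension.

We answer the question affirmatively. For every $n$, each of these graphs on $2^n$ vertices has a bijective embedding in the $n$-dimensional hypercube whose dilation and congestion are bounded by an absolute constant. In particular, the last $n$ bits of a stream can be kept in exactly $n$ cells so that each arrival changes $O(1)$ cells. The construction resembles the trajectory code for flash memories: registers are rewritten in turn, but each register finds its turn from an anchor inside the data instead of from a counter.

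**Index Terms**—graph embedding, hypercube, de Bruijn graph, shuffle-exchange graph, rewriting codes

## I. Introduction

A parallel algorithm designed for one network often has to run on another. The most direct way to transfer it is to assign processors to processors and links to short paths. We consider this problem for two classical networks.

**Definition 1.** (NETWORKS) The *hypercube* $Q_n$ has vertex set $\{0,1\}^n$, with two words adjacent if they differ in one coordinate. The *de Bruijn graph* $B_n$ has the same vertices, and an edge from $x_1x_2\cdots x_n$ to $x_2\cdots x_na$ for each $a\in\{0,1\}$. We denote its set of $2^{n+1}$ edges by $E$. □

**Definition 2.** (EMBEDDING) An *embedding* of a graph $G$ in a graph $H$ consists of an injective vertex map $F$ and, for every edge $(x,y)$ of $G$, a path in $H$ from $F(x)$ to $F(y)$. Its *dilation* is the length of the longest path. Its *congestion* is the largest number of paths that use one edge of $H$. □

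Embedding $B_n$ in $Q_n$ with low dilation was posed as a challenge around 1990 (see [2], [8], [13]). As far as we know, it has remained open whether constant dilation is possible, even in a hypercube that is larger by a constant factor.

The question is also one about storage. A vertex of $B_n$ is the content of a buffer holding the last $n$ bits of a stream. The map $F$ represents this content in $n$ binary cells, and the dilation bounds the number of cells changed by an update.

A related scheme is the *trajectory code* of Jiang, Langberg, Schwartz, and Bruck [10]. It records a walk in a data graph by an anchor and the steps taken since that anchor. Its registers are rewritten in turn, so each update touches only one of them, and a counter tells whose turn it is. For the data graph $B_n$ this is much like a circular buffer, and it falls short of an embedding in two ways. The counter depends on the history of the stream, whereas $F$ may depend only on the buffer. The counter also takes space, and $Q_n$ has none to spare.

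In this paper we also rewrite registers in turn, but use no counter. Each cell selects its own anchors among the subwords of the buffer, and asks to be rewritten when its anchor changes. A local rule spreads these requests evenly over time. As in the robust code of [10], we write random offsets, which makes the representation nearly uniform. We then correct it to an exact bijection. The result is an embedding of $B_n$ in $Q_n$ with constant dilation and constant congestion.

Section II reviews earlier work. Section III constructs and analyzes the nearly uniform code. Section IV turns it into an embedding, and Section V concludes.

## II. Overview of Related Results

Embeddings in hypercubes are surveyed in Leighton's book [13]. Constant dilation is known for binary trees [4], and for butterflies and cube-connected cycles [8]. For $B_n$, the closest result we know of is that of Baumslag, Heydemann, Opatrny, and Sotteau [2], who obtain dilation $2\lceil n/5\rceil$ in $Q_n$. Schwabe and Koch et al. [12], [16] showed that butterflies, and hence hypercubes, can emulate shuffle-type networks with constant slowdown. Those emulations replicate the computation of the guest and are not embeddings. Table I compares the embedding results.

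**Table I.** Embeddings in hypercubes.

| Guest | Host | Dilation | Ref. |
|---|---|---|---|
| Binary trees | larger by a constant factor | $O(1)$ | [4] |
| Butterfly, cube-connected cycles | smallest possible | at most 2 | [8] |
| de Bruijn graph $B_n$ | $Q_n$ | $2\lceil n/5\rceil$ | [2] |
| de Bruijn and shuffle-exchange graphs | $Q_n$ | $O(1)$, with congestion $O(1)$ | this paper |

Several of our tools are borrowed. A distinguished subword serves as an origin in the shuffle-exchange layouts of [11]. Our anchors are the minimizers of [14], [15], and our rule for marking positions is the closed-syncmer rule of [6]. Aiello and Leighton [1] used Hamming codes to embed a hypercube of cliques in a hypercube; we prove the version we need. We also use dimension exchange [5], Beneš's rearrangement argument [3], and Janson's form of Suen's inequality [9].

## III. A Nearly Uniform Code

### A. Outline

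We first construct a map $g:\{0,1\}^n\to\{0,1\}^m$, with $m=n-O(\log n)$, that changes by $O(1)$ bits along every edge and takes all values almost equally often. In Section IV, the remaining $n-m$ bits will distinguish the words with the same value.

Fix the constants $\kappa=200$, $R=2\kappa+4$, and $c=2R+28$. Let $P=2^b$ be the largest power of two with $cP\le n$, and put
$$h=\lfloor n/30\rfloor,\quad W=6h,\quad t=n-W+1,\quad m=n-cb,\quad \mu=2^{n-m}=P^c .$$
We assume throughout that $n$ is sufficiently large. In particular $P\ge\sqrt n$, and
$$\kappa h\ge 6n,\qquad W\le n/5\le m/2,\qquad \mu\ge n^{R+14}. \tag{1}$$
Binary vectors are added modulo 2, and $[m]=\{1,\dots,m\}$.

**Definition 3.** (FRAMES) The *frames* of $x\in\{0,1\}^n$ are the words
$$u_i(x)=x_ix_{i+1}\cdots x_{i+t-1},\qquad 1\le i\le W.$$
The word $x$ is *regular* if its $W$ frames are distinct. □

Thus $x$ is a trajectory $u_1,\dots,u_W$ in $B_t$. Along an edge $(x,y)$ we have $u_i(y)=u_{i+1}(x)$ for $i<W$. We regard the $m$ coordinates of $g$ as one-bit registers. Each step of the trajectory will write to a bounded number of them, and a regular trajectory will write to all of them.

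### B. The Rewriting Schedule

**Construction 1.** For each $j\in[m]$ fix a linear order $\prec_j$ on $\{0,1\}^t$. For $2h<i\le W$, say that position $i$ of $x$ is *$j$-marked* if the $\prec_j$-least of the frames $u_{i-2h},\dots,u_i$ equals $u_{i-2h}$ or $u_i$.

Associate a string of brackets with position $i$. It has one opening bracket labeled $j$ for each $j$ such that $i$ is $j$-marked, in increasing order of $j$, followed by $\kappa$ closing brackets.

For $3h\le i\le W$, concatenate the strings of positions $i-h+1,\dots,i$. Match each opening bracket, if possible, to the first closing bracket at which the substring starting from it becomes balanced. Let $S_i(x)$ be the set of labels of the brackets that are matched to closing brackets of position $i$. □

The least frame is the anchor of register $j$, a mark is a request to rewrite that register, and $S_i$ lists the requests served at position $i$.

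**Example 4.** For illustration take $\kappa=2$. Suppose two consecutive positions are marked by $\{1,4,5\}$ and $\{2\}$. Their strings are $(_1\,(_4\,(_5\,)\,)$ and $(_2\,)\,)$. The first position serves registers 4 and 5, and the second serves registers 2 and 1. □

For every word, $|S_i(x)|\le\kappa$. Moreover, $S_i(x)$ is a function of $u_{i-3h+1},\dots,u_i$, and this function does not depend on $i$.

**Lemma 5.** *The orders $\prec_j$ can be chosen so that every regular word $x$ satisfies*
$$\bigcup_{i=3h}^{W-1}S_i(x)=[m].$$

*Proof:* Choose the orders independently and uniformly. Fix a regular word and an interval $I=\{a,\dots,a+h-1\}$ with $2h<a\le W-h+1$. If $i\in I$ is $j$-marked, then at least one of the following holds:

1. $u_i$ is $\prec_j$-least among $u_{a-h},\dots,u_i$.
2. $u_{i-2h}$ is $\prec_j$-least among $u_{i-2h},\dots,u_a$.

Each event has probability at most $1/h$. The events of one type, over all $i\in I$ and $j\in[m]$, are mutually independent, because the records of a uniform permutation occur independently. Their number $X$ therefore satisfies $\mathrm E(2^X)\le\exp(n)$, and $\Pr(X>3n)\le\exp(n)/8^n$.

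There are at most $2n2^n$ choices of word, interval, and type, and $2n\exp(n)/4^n<1$. So we may fix orders for which every such interval of every regular word carries at most $6n$ marks in total.

Now let $x$ be regular and $j\in[m]$. Let $u_a$ be the $\prec_j$-least of $u_h,\dots,u_{5h-1}$. If $a\ge3h$ then $a$ is $j$-marked, and otherwise $a+2h$ is. Hence some position $i$ with $3h\le i\le5h-1$ is $j$-marked.

From the corresponding bracket to the end of position $i+h-1$, there are at most $6n$ opening brackets and exactly $\kappa h\ge6n$ closing ones. The bracket is thus matched at a position $i'$ with $i\le i'\le i+h-1\le W-2$. Whether two brackets match depends only on the string between them, so $j\in S_{i'}(x)$. ∎

We fix such orders for the rest of the paper.

### C. Code Construction

**Construction 2.** Attach two random vectors in $\{0,1\}^m$ to every $u\in\{0,1\}^t$, all independently. The vector $\xi(u)$ is uniform. The vector $\eta(u)$ is the sum of two independent, uniformly chosen unit vectors.

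Let $\mathcal F(x)$ be the set of distinct frames of $x$. Write $v|_S$ for the vector $v$ with its coordinates outside $S$ set to zero. Define
$$g(x)=\sum_{i=3h}^{W}\xi(u_i(x))\big|_{S_i(x)}+\sum_{u\in\mathcal F(x)}\eta(u). \tag{2}$$
□

The first sum makes $g(x)$ uniform when $x$ is regular. The second separates words that overlap or are periodic.

**Lemma 6.** *For every $(x,y)\in E$, the vectors $g(x)$ and $g(y)$ differ in at most $R$ coordinates.*

*Proof:* For $3h\le i<W$, term $i$ of the first sum for $y$ equals term $i+1$ for $x$. So the first sums differ by two terms, each of weight at most $\kappa$. The sets $\mathcal F(x)$ and $\mathcal F(y)$ differ in at most two frames, each contributing weight at most 2. ∎

For $e=(x,y)\in E$ and $0\le l\le R$, let $\varphi_l(e)$ be obtained from $g(x)$ by flipping the first $l$ coordinates in which it differs from $g(y)$, or all of them if there are fewer. Thus $\varphi_0(e)=g(x)$ and $\varphi_R(e)=g(y)$. These intermediate points will be needed to control congestion.

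### D. Analysis of the Load

Let $U\subseteq\{0,1\}^t$. Call a word $y$ *free* if it is regular and has no frame in $U$, and *tied* otherwise. Put $d(y)=|\mathcal F(y)\setminus U|$. We need two claims.

**Claim 7.** *Condition on any values of $\xi(u)$ and $\eta(u)$ for $u\in U$. Let $e=(x,y)\in E$, $0\le l\le R$, and $z\in\{0,1\}^m$.*

1. *If $y$ is free, then $\Pr(\varphi_l(e)=z)=2^{-m}$.*
2. *For every $y$, we have $\Pr(g(y)=z)\le2^{-d(y)}$ and $\Pr(\varphi_l(e)=z)\le n^R2^{-d(y)}$.*

*Proof:* For the first part, condition further on all variables except $\xi(u_i(y))$ for $3h\le i<W$. The two terms in which the first sums for $x$ and $y$ differ involve $\xi(u_{3h-1}(y))$ and $\xi(u_W(y))$. As $y$ is regular, these are now fixed. Hence $g(x)+g(y)$ is fixed, and $\varphi_l(e)$ is $g(y)$ plus a fixed vector. By Lemma 5, each coordinate of $g(y)$ includes at least one unconditioned uniform bit, and different coordinates use different bits. So $g(y)$ is uniform.

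For the second part, put $d=d(y)$ and condition on all variables except $\eta(u)$ for $u\in\mathcal F(y)\setminus U$. Then $g(y)$ is a fixed vector plus a sum of $2d$ independent uniform unit vectors. Splitting this sum into two halves and applying the Cauchy–Schwarz inequality shows that zero is its most likely value. The sum vanishes only if its terms can be grouped into equal pairs. For $d\ge1$ this has probability at most
$$\frac{1\cdot3\cdots(2d-1)}{m^d}\le\left(\frac dm\right)^d\le2^{-d},$$
since $d\le W\le m/2$. The case $d=0$ is trivial. Finally, $\varphi_l(e)=z$ forces $g(y)$ into the ball of radius $R$ around $z$, which has at most $n^R$ points. ∎

**Claim 8.** *If $|U|\le n^3$, then*
$$\sum_{y\text{ tied}}2^{-d(y)}\le8n^{12}.$$

*Proof:* For a regular word put $\Gamma(y)=\emptyset$. For any other word, choose $u_i=u_{i+p}$ with $p\ge1$ minimal, and put $\Gamma(y)=\{u_i,\dots,u_{i+p-1}\}$. This set has $p$ elements. It consists of the length-$t$ subwords of a sequence of period $p$, so it is determined by $p$ and any one of its elements. There are at most $2^p$ such sets of size $p$.

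We first show that every repeated frame of $y$ lies in $\Gamma(y)$. Suppose $u_{i'}=u_{i'+p'}$. The segments $y_i\cdots y_{i+p+t-1}$ and $y_{i'}\cdots y_{i'+p'+t-1}$ have periods $p$ and $p'$, respectively. Both contain $y_W\cdots y_t$, whose length is at least $2W\ge p+p'$.

By the Fine–Wilf theorem [7], a word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gamma=\gcd(p,p')$. The common part contains a full period of each segment, so both segments, and hence their union, have period $\gamma$. Minimality of $p$ gives $\gamma=p$, and therefore $u_{i'}\in\Gamma(y)$.

Now fix $\Gamma$ and consider the tied words with $\Gamma(y)=\Gamma$. Each has a frame in $U\cup\Gamma$. Let $a$ and $a'$ be the first and last positions of such frames. The frames before $a$ and after $a'$ lie outside $U\cup\Gamma$, so they are distinct. Consequently,
$$d(y)\ge|\Gamma\setminus U|+(a-1)+(W-a').$$
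Since $a'-a<t$, the word $y$ is determined by $a$, $a'$, $u_a$, $u_{a'}$, and its $(a-1)+(W-a')$ outer bits. These words thus contribute at most
$$n^2|U\cup\Gamma|^2\,2^{-|\Gamma\setminus U|}\le4n^8\,2^{-|\Gamma\setminus U|}.$$

It remains to sum $2^{-|\Gamma\setminus U|}$ over $\Gamma$. The empty set contributes 1. At most $n|U|$ sets meet $U$. For each $p$, the sets of size $p$ that avoid $U$ contribute at most 1 in total. The sum is at most $1+n|U|+n\le2n^4$. ∎

For lower bounds on the load we use the following inequality [9, Theorem 10]. Let $\{I_y\}$ be a finite family of indicator variables. Let $\sim$ be a graph on the indices such that disjoint index sets with no edge between them carry independent subfamilies. Put
$$\lambda=\sum_y\mathrm E(I_y),\qquad\Delta=\sum_{\{y,y'\}:\,y\sim y'}\mathrm E(I_yI_{y'}),\qquad\delta=\max_y\sum_{y'\sim y}\mathrm E(I_{y'}).$$
Then for $0\le\varepsilon\le1$,
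$$\Pr\Big(\sum_yI_y\le(1-\varepsilon)\lambda\Big)\le\exp\left(-\min\left\{\frac{\varepsilon^2\lambda^2}{8\Delta+2\lambda},\ \frac{\varepsilon\lambda}{6\delta}\right\}\right). \tag{3}$$

**Theorem 9.** *There is an outcome of Construction 2 such that, for all $z\in\{0,1\}^m$ and $0\le l\le R$,*
$$\left(1-\tfrac1n\right)\mu\le|g^{-1}(z)|\le\left(1+\tfrac1n\right)\mu\qquad\text{and}\qquad|\varphi_l^{-1}(z)|\le3\mu .$$

*Proof:* We start with the upper bounds. Fix $z$ and $l$, and let $Z=|\varphi_l^{-1}(z)|$ and $k=4n^2$. Take any list of fewer than $k$ edges, and let $U$ be the set of frames of their endpoints. Then $|U|\le k(W+1)\le n^3$.

The values of $\varphi_l$ on the listed edges are determined by the variables attached to $U$. Every word is the head of exactly two edges. So by Claims 7 and 8 and by (1), the expectation of $Z$ conditioned on these variables is at most
$$2^{n+1-m}+16n^{R+12}\le2\mu\left(1+\tfrac1{2n}\right).$$
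Expanding $Z^{i-1}$ as a sum over lists of edges gives $\mathrm E(Z^i)\le2\mu(1+\frac1{2n})\,\mathrm E(Z^{i-1})$ for $1\le i\le k$. By Markov's inequality,
$$\Pr\left(Z>2\mu\left(1+\tfrac1n\right)\right)\le\left(1-\frac1{2n+2}\right)^{4n^2}\le\exp(-n).$$
Since $|\varphi_R^{-1}(z)|=2|g^{-1}(z)|$, this covers both upper bounds.

For the lower bound, let $I_y$ indicate the event $g(y)=z$, where $y$ ranges over the regular words. Let $y\sim y'$ if the two words are distinct and share a frame. Since $I_y$ depends only on the variables attached to $\mathcal F(y)$, inequality (3) applies.

Claim 7 with $U=\emptyset$ and $l=R$ gives $\mathrm E(I_y)=2^{-m}$. At most $n^22^{n-t}$ words are not regular, so $\lambda\ge(1-\frac1{2n})\mu$. A word shares a frame with at most $n^22^W$ others, so $\delta\le1$. With $U=\mathcal F(y)$, every neighbor of $y$ is tied, and Claims 7 and 8 give
$$\sum_{y'\sim y}\mathrm E(I_yI_{y'})\le2^{-m}\cdot8n^{12}.$$
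Hence $\Delta\le8n^{12}\lambda$. For $\varepsilon=1/(2n)$, the minimum in (3) exceeds $n$ by (1). Thus $|g^{-1}(z)|<(1-\frac1n)\mu$ has probability at most $\exp(-n)$.

The total failure probability is at most $(R+2)2^m\exp(-n)<1$. ∎

## IV. From the Code to an Embedding

Fix a map $g$ as in Theorem 9. The remaining steps are deterministic.

### A. Exact Balancing

**Lemma 10.** *There is a map $g':\{0,1\}^n\to\{0,1\}^m$ that takes every value exactly $\mu$ times, such that $g'(x)$ and $g(x)$ differ in at most one coordinate for every $x$.*

*Proof:* Place mass $|g^{-1}(z)|$ at each vertex $z$ of $Q_m$. For $j=1,\dots,m$ in turn, equalize the masses at the two ends of every edge in direction $j$. All masses remain within $\mu/n$ of $\mu$, and at the end all equal $\mu$. Each edge is used once and carries at most $\mu/n$.

The total outflow from $z$ is therefore at most
$$m\mu/n\le\left(1-\tfrac1n\right)\mu\le|g^{-1}(z)|.$$
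So the same edge flows can be drawn entirely from the original masses. This gives a fractional assignment in which each word $x$ goes to $g(x)$ or its neighbors, and each vertex receives $\mu$. By integrality of bipartite flows there is an integral such assignment. ∎

### B. Coordinates That Are Cheap to Change

The rank of $x$ among the words with the same value of $g'$ may change arbitrarily along an edge. It takes $cb=\Theta(\log n)$ bits, so we need a representation in which all of them can be changed at constant cost.

Let $D=\{0,\dots,P-1\}$. For a point of $\{0,1\}^m\times D^c$, call its first $m$ entries *bits* and its last $c$ entries *digits*.

**Construction 3.** Choose $c$ disjoint blocks of $P-1$ coordinates of $Q_n$. Within a block, number the coordinates $1,\dots,P-1$. Write $\mathbf 1_v$ for the $v$-th unit vector, and set $\mathbf 1_0=0$. The Hamming code of the block consists of the vectors whose support has bitwise XOR zero. It has dimension $P-1-b$, and every vector in the block is uniquely a codeword plus $\mathbf 1_\rho$ with $\rho\in D$.

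For each $v\in\{1,\dots,P-1\}$ that is not a power of two, let $2^a$ be the largest power of two dividing $v$. Put $v'=v-2^{a+1}$ and
$$\beta_v=\mathbf 1_v+\mathbf 1_{v-1}+\mathbf 1_{v'}+\mathbf 1_{v'-1}.$$
Both $v$ and $v'$ are positive odd multiples of $2^a$. Hence $v\oplus(v-1)=v'\oplus(v'-1)$, and $\beta_v$ is a codeword. These $P-1-b$ vectors have distinct largest coordinates, so they form a basis of the code.

The vectors $\beta_v$ of all blocks, together with the unit vectors outside the blocks, form a list of $m$ *generators*. Define $\Psi(z,\rho_1,\dots,\rho_c)$ to be the sum of the generators selected by $z\in\{0,1\}^m$, plus $\mathbf 1_{\rho_i}$ in block $i$ for each $i$. Then $\Psi$ is a bijection from $\{0,1\}^m\times D^c$ onto $\{0,1\}^n$. □

Every generator has weight at most 4. Since $v\mapsto v'$ is injective, every coordinate belongs to at most 4 generators.

**Example 11.** For $P=8$, the supports of $\beta_3,\beta_5,\beta_6,\beta_7$ are $\{1,2,3\}$, $\{2,3,4,5\}$, $\{1,2,5,6\}$, and $\{4,5,6,7\}$. □

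### C. Routing

Call a map on $E$ *light* if it takes each value at most 3 times. A *stage* is a pair of light maps $f,f':E\to\{0,1\}^m\times D^c$ such that, for every $e$, the points $f(e)$ and $f'(e)$ differ in at most one entry.

**Lemma 12.** *For every stage, the pairs $\Psi(f(e)),\Psi(f'(e))$, $e\in E$, can be joined in $Q_n$ by paths of length at most 4 with congestion at most 36.*

*Proof:* If a bit changes, flip the coordinates of its generator in increasing order. A given edge of $Q_n$ determines the first vertex of such a path once we know the generator (at most 4 choices) and the direction of traversal (2 choices). So it lies on at most 24 such paths.

If a digit changes, the two vertices are at distance at most 2, and we use a shortest path. Every edge of this path contains its first or last vertex. By lightness, a given edge lies on at most 12 such paths. ∎

**Lemma 13.**

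1. *Let $A$ and $A'$ be finite sets, and let $\varphi,\varphi':E\to A$ each take every value at most $3|A'|$ times. Then there is $\rho:E\to A'$ such that $(\varphi,\rho)$ and $(\varphi',\rho)$ are both light.*
2. *Two light maps $E\to\{0,1\}^m\times D^c$ that agree in all bits are connected by a chain of at most $2c$ stages.*

*Proof:* For the first part, form the bipartite multigraph on two copies of $A$ with one edge from $\varphi(e)$ to $\varphi'(e)$ for each $e$. Its degrees are at most $3|A'|$. By König's theorem it has a proper edge coloring with color set $A'\times\{1,2,3\}$. Let $\rho(e)$ be the first component of the color of $e$.

For the second part, suppose that light maps $f$ and $f'$ agree except possibly in digits $1,\dots,i$. Delete digit $i$ from both. The resulting maps take each value at most $3P$ times, so the first part applies with $A'=D$. Replace digit $i$ of both maps by $\rho$. This takes one stage on each side, and leaves light maps that agree except possibly in digits $1,\dots,i-1$. Apply this for $i=c,c-1,\dots,1$. ∎

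**Theorem 14.** *There is an absolute constant $C$ such that, for every $n$, the de Bruijn graph $B_n$ has an embedding in $Q_n$ with a bijective vertex map, dilation at most $C$, and congestion at most $C$.*

*Proof:* Finitely many values of $n$ affect only $C$, so let $n$ be large. Each fiber of $g'$ has $\mu=|D^c|$ elements. Choose $r:\{0,1\}^n\to D^c$ to be bijective on each fiber. Then
$$F(x)=\Psi(g'(x),r(x))$$
is a bijection of $\{0,1\}^n$.

For $e=(x,y)$ put $\varphi_{-1}(e)=g'(x)$ and $\varphi_{R+1}(e)=g'(y)$. By Theorem 9 and Lemma 10, each of $\varphi_{-1},\dots,\varphi_{R+1}$ takes every value at most $3\mu$ times. Consecutive maps in this list differ in at most one bit on each edge.

For $-1\le l\le R$, Lemma 13(1) gives $\rho_l:E\to D^c$ such that $(\varphi_l,\rho_l)$ and $(\varphi_{l+1},\rho_l)$ form a stage. Consider the sequence
$$(g'(x),r(x)),\ (\varphi_{-1},\rho_{-1}),\ (\varphi_0,\rho_{-1}),\ (\varphi_0,\rho_0),\ \dots,\ (\varphi_{R+1},\rho_R),\ (g'(y),r(y))$$
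of maps on $E$. All are light; the first and last take each value exactly twice. Of the transitions, $R+2$ are the stages just constructed. The other $R+3$ preserve all bits, so Lemma 13(2) replaces each of them by at most $2c$ stages.

In total there are at most $J=R+2+2c(R+3)$ stages. Concatenate the paths of Lemma 12 and remove any cycles. This joins $F(x)$ to $F(y)$ for every edge, with dilation at most $4J$ and congestion at most $36J$. ∎

### D. Optimality and Consequences

The host in Theorem 14 has the smallest possible size, and the dilation and congestion are optimal up to constant factors. Dilation 1 is impossible for $n\ge2$, since $B_n$ contains a triangle and $Q_n$ is bipartite.

The *shuffle-exchange graph* on $\{0,1\}^n$ joins each word to its cyclic shift and to the word with the last bit flipped.

**Corollary 15.** *The shuffle-exchange graph on $2^n$ vertices has a bijective embedding in $Q_n$ with dilation and congestion at most $2C$.*

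*Proof:* A cyclic shift is an edge of $B_n$. The words $x_1\cdots x_{n-1}0$ and $x_1\cdots x_{n-1}1$ are joined in $B_n$ through their common predecessor $0x_1\cdots x_{n-1}$. These routes have length at most 2 and use each edge of $B_n$ at most twice. Compose them with the embedding of Theorem 14. ∎

Storing $F(x)$ in place of $x$ gives the following.

**Corollary 16.** *The last $n$ bits of a stream can be represented in exactly $n$ rewritable binary cells, so that the cell contents depend only on those bits and each arrival changes at most $C$ cells.*

## V. Concluding Remarks

We showed that the de Bruijn and shuffle-exchange graphs embed in the hypercube of the same size with constant dilation and congestion. The main step was to schedule the rewriting of registers by anchors read from the data.

Our constants are large, and we have not tried to optimize them. The proof is probabilistic and uses tables of size exponential in $n$. It remains open whether dilation 2 is possible, and whether a constant-dilation bijection and its inverse can be computed in time polynomial in $n$.
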